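\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\J}{\mathbb J}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title[The butterfly effect on lattices of coadjoint orbits]{Noise, dissipation and the butterfly effect on lattices of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study infinite lattices of compact coadjoint orbits with isotropic noise and double bracket dissipation. Examples are the stochastic Landau--Lifshitz--Gilbert lattice and lattices of rigid bodies. For every non-zero coupling, every noise amplitude and every lattice dimension, we prove that weak dissipation gives chaos in space and time. Two solutions with the same noise which differ by $\epsilon$ at one site differ by an amount of order one at distance $r$ after a time of order $r+\log(1/\epsilon)$. Thus the butterfly velocity is positive. Moreover, the top Lyapunov exponent is bounded below independently of the volume, and the sample measures of the infinite system have no atoms. An example shows that stronger dissipation can synchronise the same lattice.
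\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Reduction by symmetry turns a mechanical system on a Lie group into a Lie--Poisson equation, whose solutions stay on coadjoint orbits. Noise which respects these orbits can be introduced through a variational principle \cite{Holm}, and the double bracket of \cite{BKMR} removes energy without leaving them. Arnaudon, De Castro and Holm \cite{ADH} combined the two mechanisms. They found that isotropic noise produces a Gibbs measure, and they observed numerically that the stochastic rigid body has a strange random attractor when the dissipation is weak. They asked for a proof that the top Lyapunov exponent is positive, for more information on the random attractors, and for extensions to infinite dimensional groups. They also noted that the stochastic Landau--Lifshitz--Gilbert (LLG) equation has the same structure.

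For a fixed finite dimensional system, there are now several ways to prove that a Lyapunov exponent is positive. The entropy criterion of Furstenberg \cite{Fur} was adapted to stochastic flows by Baxendale \cite{Bax}, and was made quantitative through the Fisher information by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}. Recent results include lower bounds for volume preserving flows on compact manifolds \cite{LLZ}, shear-induced chaos in the Hopf normal form \cite{CE}, and exact small noise asymptotics for an Euler triad \cite{KP}. In finite dimensions, a positive exponent also makes the two-point motion leave the diagonal \cite{BS,DKK}.

The systems of statistical mechanics consist of many coupled orbits. Such networks were introduced in this framework by Arnaudon and Takao \cite{AT}, and they include the classical Heisenberg model. Here chaos has a spatial meaning as well. A small change to one spin is expected to grow, to saturate, and to invade a region whose radius increases linearly in time. This is the \emph{butterfly effect}, and the speed of invasion is the \emph{butterfly velocity}. It has been studied extensively by simulation and by heuristic arguments, see \cite{Das,KHN} and, more recently, \cite{RRBM}. The transition to synchronisation under a common noise has been studied in the same way \cite{BLT}. Upper bounds on the speed of a perturbation are classical \cite{MPPT}, and the speed can be computed for Haar random quantum circuits \cite{NVH}. We know of no earlier proof of a positive lower bound for a lattice of classical spins with Hamiltonian interactions and thermal noise.

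Three difficulties separate this problem from the finite dimensional one. The entropy criterion loses a factor equal to the dimension. A growing perturbation may drift away and leave its starting point undisturbed. Finally, once the perturbation has saturated somewhere, its front is no longer governed by the linearised equation, and contributions from different sites may cancel.

We overcome these difficulties with no assumption of weak coupling or strong noise. The main tool is the part of the noise that lies in the isotropy algebra of the solution. It has no effect on that solution, but it rotates any perturbation of it. We use it, in the manner of Bismut's approach to hypoellipticity \cite{Bis}, to rule out cancellations. Growth then comes from an entropy balance per site. This step combines the Fisher information of \cite{BBPS} with the observation of Fritz, Funaki and Lebowitz \cite{FFL} that, on a lattice, invariance under the noise and the Hamiltonian flow yields invariance under local commutators.

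\subsection*{Main contributions of this work}
Let $\delta_z(t)$ be the difference at the site $z$ between two solutions driven by the same noise, and let $N_x(\delta)=\sup_z e^{-\kappa|z-x|}|\delta_z|$. The main result, Theorem \ref{main}, states that for weak dissipation there are $\kappa,p,\gamma,C>0$ such that
\[
\E\, N_x(\delta(t))^{-p}\le Ce^{-\gamma t}N_x(\delta(0))^{-p}+C
\]
for all sites, all times and all pairs of distinct initial conditions. It holds on $\Z^d$ and, with the same constants, on all large tori. The butterfly effect is deduced from it in Theorem \ref{butterfly}, and the consequences for random attractors in Corollary \ref{attractor}.

Section \ref{model} introduces the equations and two properties of the noise. Section \ref{transport} shows that steep perturbations advance, and Section \ref{growth} shows that small perturbations grow. These two estimates are combined in Section \ref{RA}. Section \ref{example} treats the rigid body lattice and exhibits a transition to synchronisation. Three standard estimates are proved in the appendix.

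\section{Structure preserving stochastic lattices}\label{model}

\subsection{The equations of motion}
Let $G$ be a compact connected Lie group with simple Lie algebra $\fg$. We identify $\fg$ with its dual by an invariant inner product, and write $g\xi$ for $\mathrm{Ad}_g\xi$. Since $\fg$ is simple, the orbit of a non-zero vector spans $\fg$ and has mean zero. Fix an orbit $\cO=G\mu^\circ$ with $\mu^\circ\neq0$. Let $\vol$ be its invariant probability measure, $\fm=[\fg,\mu^\circ]$ its tangent space at $\mu^\circ$, and $m=\dim\fm$.

The lattice $\Lambda$ is $\Z^d$, $d\geq1$, or a torus $\Lambda_M=(\Z/M\Z)^d$, whose sites we represent in the cube $(-M/2,M/2]^d$. We write $|x-y|$ for the graph distance and $B_r(y)$ for its closed balls. Given a smooth function $h$ on $\fg$ and a symmetric operator $\J\neq0$ on $\fg$, the formal Hamiltonian and its gradient are
\[
H=\sum_xh(\mu_x)-\sum_{\text{edges }\{x,y\}}\langle\mu_x,\J\mu_y\rangle,\qquad
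\Omega_x=\nabla h(\mu_x)-\sum_{y\sim x}\J\mu_y .
\]
We study the equation of \cite{ADH,AT} on $\cO^\Lambda$,
\begin{equation}\label{SDE}
d\mu_x=[\Omega_x,\mu_x]\,dt+\theta\,[\mu_x,[\mu_x,\Omega_x]]\,dt+\sigma\,[\circ\, dW_x,\mu_x].
\end{equation}
The $W_x$ are independent standard Wiener processes in $\fg$, $\sigma>0$, and $0\le\theta\le1$. The sign of the double bracket is the one that lowers the energy. On a torus, the unique stationary law is the Gibbs measure proportional to $e^{-2\theta H/\sigma^2}$. The drift equals $[\xi_x,\mu_x]$, where
\[
\xi_x(\mu)=\Omega_x-\theta[\mu_x,\Omega_x].
\]
Unless stated otherwise, positive constants $c,C$ depend only on $(G,\cO,h,\J,\sigma,d)$.

Let $dg_x=\sigma(\circ\,dW_x)g_x$ with $g_x(0)=e$. The variables $g_x^{-1}\mu_x$ solve an ordinary differential equation with a uniformly Lipschitz, nearest neighbour right hand side. Hence \eqref{SDE} has a unique global solution for every family of continuous paths $g_x$, and it defines a flow.

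\subsection{Perturbations and weighted norms}
A \emph{finite perturbation} of a solution $\mu$ is the difference $\delta=\mu'-\mu$, where $\mu'$ is another solution with the same noise. An \emph{infinitesimal perturbation} is a tangent vector $v_x\in T_{\mu_x}\cO$ which grows at most exponentially in $|x|$ and evolves by the linearised equation. The word perturbation and the letter $\delta$ cover both cases, and we always assume $\delta(0)\neq0$.

Define frames $a_x(t)\in G$ by
\[
da_x=(\xi_x\,dt+\sigma\circ dW_x)\,a_x,\qquad a_x(0)\mu^\circ=\mu_x(0).
\]
Then $\mu_x=a_x\mu^\circ$. The variables $\tilde\delta_x=a_x^{-1}\delta_x$ and $\tilde v_x=a_x^{-1}v_x\in\fm$ satisfy
\begin{align}
\tfrac{d}{dt}\tilde\delta_x&=\big[a_x^{-1}\big(\xi_x(\mu+\delta)-\xi_x(\mu)\big),\,\mu^\circ+\tilde\delta_x\big],\label{fin}\\
\tfrac{d}{dt}\tilde v_x&=\big[a_x^{-1}d\xi_x(\mu)v,\,\mu^\circ\big].\label{inf}
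\end{align}
By the mean value theorem, both can be written as linear equations with uniformly bounded nearest neighbour coefficients.

A \emph{$\kappa$-weight} is a function $w:\Lambda\to\mathbb R$ with $|w(x)-w(y)|\le\kappa$ for $x\sim y$. Put $\|\delta\|_w=\sup_xe^{-w(x)}|\delta_x|$. In this norm, and in the corresponding weighted $\ell^1$ norm, the coefficients define an operator of norm at most $Ce^\kappa$. The propagator over a time $\tau$ therefore differs from the identity by at most $\exp(Ce^\kappa\tau)-1$, and
\begin{equation}\label{lip}
\big|\log\|\delta(t)\|_w-\log\|\delta(s)\|_w\big|\le Ce^\kappa|t-s| .
\end{equation}
These bounds are deterministic. In particular, the blocks $K_{s,t}(x,z):\fm\to\fm$ of the propagator of \eqref{inf} satisfy
\begin{equation}\label{LR}
\|K_{s,t}(x,z)\|\le e^{C(t-s)-|x-z|}.
\end{equation}
A site $y$ is a \emph{peak} of $\delta$ for $w$ if the supremum in $\|\delta\|_w$ is attained at $y$. In that case $\delta$ is \emph{$\kappa$-regular at $y$}, which means that $|\delta_z|\le e^{\kappa|z-y|}|\delta_y|$ for all $z$.

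\begin{lemma}\label{cont}
Consider a sequence of systems, on $\Z^d$ or on tori with $M\to\infty$, with $\theta_k\to\theta$ and the same noise at each site. Let $\delta^k$ be perturbations, all of the same type, and let $0<\epsilon_k\to\epsilon$. Suppose that $a^k_x(0)$ and $\delta_x^k(0)/\epsilon_k$ converge for each $x$, that the latter limit is not identically zero, and that $|\delta^k_x(0)|\le C\epsilon_ke^{\kappa|x|}$. Then $\tilde\delta^k_x(t)/\epsilon_k$ converges for every $x$, $t$ and noise path. If the $\delta^k$ are finite and $\epsilon>0$, the limit is $\epsilon^{-1}$ times a finite perturbation on $\Z^d$. Otherwise it is an infinitesimal perturbation on $\Z^d$.
\end{lemma}

\begin{proof}
On bounded time intervals, $g_x^{-1}a_x^k$ and $\tilde\delta_x^k/\epsilon_k$ are bounded and Lipschitz in $t$, uniformly in $k$, with constants $O(e^{\kappa|x|})$. Every limit point solves the limiting equations, and these have a unique solution in that class.
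\end{proof}

\subsection{Perturbations do not vanish}
The next result uses the hypothesis $\J\neq0$.

\begin{proposition}\label{nonzero}
Let $\Lambda=\Z^d$, and fix $t>0$ and a site $x$.
\begin{enumerate}
\item For every finite perturbation, $\delta_x(t)\ne0$ almost surely.
\item Let $\theta=0$, and let $\ell\neq0$ be a linear functional on $\fm$. For every infinitesimal perturbation, $\ell(\tilde v_x(t))\ne0$ almost surely.
\end{enumerate}
Moreover, $\Prob(|\delta_x(t)|\le\epsilon)$ and $\Prob(|\ell(\tilde v_x(t))|\le\epsilon)$ tend to zero with $\epsilon$, uniformly over the following data. In (1), $\theta$ is arbitrary and $\|\delta(0)\|_{\kappa|\cdot-x|}\ge c$, for fixed $\kappa,c>0$. In (2), $v(0)$ is $\kappa$-regular at $y$ and $|v_y(0)|=1$, for fixed $\kappa$ and $y$.
\end{proposition}

\begin{proof}
In case (1), choose any non-zero $\ell$ and extend it to $\fg$ by orthogonal projection. The derivative $X=\frac d{dt}\ell(\tilde\delta_x)$ is a smooth function of $a_x$, $\tilde\delta_x$ and the pairs $(\mu_z,\delta_z)$ with $z\sim x$. The noise $W_x$ acts on these variables by $a_x\mapsto ga_x$. The noise $W_z$ acts by $(\mu_z,\delta_z)\mapsto(g'\mu_z,g'\delta_z)$. Neither acts on $\tilde\delta_x$.

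Work on the event that $\delta_x(t)=0$ in case (1), or that $\ell(\tilde v_x(t))=0$ in case (2). Repeated use of Lemma \ref{ito} shows that all derivatives of $X$ of positive order along these actions vanish almost surely at time $t$. By \eqref{fin} with $\tilde\delta_x=0$, or by \eqref{inf} with $\theta=0$, the part of $X$ that depends on a neighbour $z$ is $\ell'(a_x^{-1}\J\delta_z)$, where
\[
\ell'(b)=-\ell\big([(1-\theta\ad_{\mu^\circ})b,\mu^\circ]\big).
\]
This functional is non-zero, because $1-\theta\ad_{\mu^\circ}$ is invertible. The analytic function
\[
(g,g')\mapsto\ell'\big((ga_x)^{-1}\J g'\delta_z\big)
\]
is therefore independent of $g'$. Its mean over $g'$ is zero, so it vanishes identically. If $\delta_z(t)\neq0$, the vectors $(ga_x)^{-1}\J g'\delta_z$ span $\fg$, which is impossible. Hence $\delta_z(t)=0$ for all $z\sim x$. By induction $\delta(t)=0$ at every site, and this contradicts \eqref{lip}.

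The two classes of initial data, together with the initial frames, are compact in the product topology. Uniformity follows from Lemma \ref{cont} and Fatou's lemma.
\end{proof}

\subsection{Kicks along the isotropy algebra}
Take a generic element $\beta$ of a maximal abelian subalgebra containing $\mu^\circ$, and put $D=\ad_\beta$. Then $D\mu^\circ=0$. The space $\fm$ is a sum of root planes $\fm_i$, and the $m$ complex eigenvalues of $D$ on $\fm$ are distinct and non-zero.

Fix a site $y$, a time window $[s,s+\tau]$ with $\tau\le1$, and $u\in[0,1]$. The \emph{kicked perturbation} $\delta^u=a\tilde\delta^u$ is obtained by adding the term $uD\tilde\delta_y^u$ to the $y$-th equation of \eqref{fin} or \eqref{inf} during the window. The frames and the initial data are unchanged.

\begin{lemma}\label{kick}
Let $\mathcal E$ be an event determined by $\mu$, $\delta$ and the increments of the noise outside the window. Let $\mathcal E^u$ be the same event with $\delta^u$ in place of $\delta$. Then
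\[
\Prob(\mathcal E)^2\le C\int_0^1\Prob(\mathcal E^u)\,du .
\]
\end{lemma}

\begin{proof}
Add the adapted drift $\sigma^{-1}u\,a_y(t)\beta\,dt$ to $dW_y$ during the window. Since $[a_y\beta,\mu_y]=0$, the solution $\mu$ is unchanged, while $\delta$ becomes $\delta^u$. Girsanov's theorem gives $\Prob(\mathcal E)=\E[Z\mathbf 1_{\mathcal E^u}]$ with $\E Z^2\le\exp(|\beta|^2/\sigma^2)$. Apply the Cauchy--Schwarz inequality and integrate over $u$.
\end{proof}

\paragraph{\bf Summary.} The weighted size of a perturbation changes at a bounded logarithmic rate. The perturbation reaches every site at once, and it may be rotated at any site at a bounded cost in probability.

\section{Transport of perturbations}\label{transport}

In this section and the next, $\theta=0$, and $\Lambda=\Z^d$ unless a torus is specified.

\subsection{The advance of a steep perturbation}
For a $\kappa$-weight, \eqref{lip} allows the logarithm of the norm to fall by $Ce^\kappa$ in unit time. We show that the expected loss is only of order $\kappa$, and that it becomes a gain when the peak lies on a slope of the weight.

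\begin{proposition}\label{advance}
There is a constant $C_1$ such that, for each integer $n\geq1$, the following holds for all sufficiently large $\kappa$. Let $w$ be a $\kappa$-weight, and let $\delta$ be a finite or infinitesimal perturbation such that $\delta(0)$ has a peak at $y$. Put $\Delta=\log\big(\|\delta(1)\|_w/\|\delta(0)\|_w\big)$. Then $\E\Delta\ge-C_1\kappa$. If $w(z)\le w(y)-\kappa n/2$ for some $z\in B_n(y)$, then
\[
\E\Delta\ge(n/4-C_1)\kappa .
\]
\end{proposition}

\begin{proof}
Write $r=|\delta_y(0)|$. We claim that, for a constant $C_0$ independent of $n$ and for all large $\kappa$,
\begin{align}
\Prob\Big(\max_{z\in B_{C_0}(y)}|\delta_z(1)|<e^{-7\kappa}r\Big)&\le e^{-\kappa},\label{Ta}\\
\Prob\big(|\delta_z(1)|<e^{-7\kappa}r\big)&\le\tfrac12\qquad\text{for each }z\in B_n(y).\label{Tb}
\end{align}
By \eqref{Ta} and \eqref{lip}, the negative part of $\Delta$ has expectation at most $(7+C_0)\kappa+C$. Under the additional hypothesis, \eqref{Tb} gives $\Delta\ge(n/2-7)\kappa$ with probability at least $\frac12$. The proposition thus follows from the claim.

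Put $\zeta=D\tilde\delta_y(0)$. Since $D$ is invertible on $\fm$, there is $c_0>0$ such that $|\zeta|\ge cr$ whenever $\delta$ is infinitesimal or $r\le c_0$.

Suppose first that $\delta$ is finite and $r>c_0$. By \eqref{lip}, $\|\delta(1)\|_{|\cdot-y|}\ge c$. As $\delta(1)$ is uniformly bounded, some site in a fixed ball $B_{C_0}(y)$ has $|\delta_z(1)|\ge c$. This gives \eqref{Ta}, and \eqref{Tb} follows from Proposition \ref{nonzero}(1).

In the remaining cases, kick at $y$ during $[0,\tau]$, with $\tau=e^{-3\kappa}$. Let $L^u_{s,t}$ be the propagator of the kicked equation, linearised along $\tilde\delta^u$, and let $L=L^0_{0,1}$. Regarding $D\tilde\delta_y^u(s)$ as a vector supported at $y$, we have
\[
\partial_u\tilde\delta^u(1)=\int_0^\tau L^u_{s,1}D\tilde\delta^u_y(s)\,ds .
\]
For $s\le\tau$, Gronwall's inequality gives $L^u_{s,1}=L+O(\tau)$ as operators on $\ell^\infty$. Since $\delta(0)$ is $\kappa$-regular at $y$, we also have $\tilde\delta_y^u(s)=\tilde\delta_y(0)+O(\tau e^\kappa r)$. Hence
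\[
\sup_z\big|\partial_u\tilde\delta^u_z(1)-\tau(L\zeta)_z\big|\le C\tau e^{-2\kappa}r .
\]
Suppose that $|(L\zeta)_z|\ge e^{-\kappa}r$. Then the component of $\tilde\delta_z^u(1)$ along $(L\zeta)_z$ has $u$-derivative at least $\frac12e^{-4\kappa}r$. Consequently
\begin{equation}\label{smallu}
\mathrm{Leb}\{u\in[0,1]:|\delta_z^u(1)|<e^{-7\kappa}r\}\le4e^{-3\kappa}.
\end{equation}

The vector $a_y(0)\zeta$ is tangent to $\cO$ at $\mu_y'(0)$ in the finite case, and at $\mu_y(0)$ in the infinitesimal case. Up to a change of frame, $L\zeta$ is therefore the value at time one of an infinitesimal perturbation of a solution of \eqref{SDE}, started at the single site $y$. It satisfies $\|L\zeta\|_{|\cdot-y|}\ge cr$ and $\|L\zeta\|_\infty\le Cr$. After enlarging $C_0$, some $z\in B_{C_0}(y)$ thus has $|(L\zeta)_z|\ge cr$. By \eqref{smallu} and Lemma \ref{kick}, the square of the probability in \eqref{Ta} is at most $Ce^{-3\kappa}$.

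In the same way, the square of the probability in \eqref{Tb} is at most
\[
Ce^{-3\kappa}+C\,\Prob\big(|(L\zeta)_z|<e^{-\kappa}r\big).
\]
This tends to zero uniformly as $\kappa\to\infty$, by Proposition \ref{nonzero}(2). The vector $\zeta$ is supported at one site, so its regularity does not depend on $\kappa$.
\end{proof}

\subsection{Regularity at most times}
A perturbation cannot keep gaining at the rate just found. Its peak must therefore spend most of the time near a given site.

\begin{corollary}\label{harnack}
For $\kappa\ge1$ and $\eta>0$, there are $\kappa'>\kappa$ and $n$ with the following property. Let $v$ be an infinitesimal perturbation with $v(0)$ $\kappa$-regular at $y$. Let $p_j$ be the probability that $v(j)$ has no peak in $B_n(y)$ for the weight $\kappa'|\cdot-y|$. Then $\sum_{0\le j<t}p_j\le\eta t$ for every integer $t\ge1$.
\end{corollary}

\begin{proof}
Normalise $|v_y(0)|=1$, and put $V(j)=\log\|v(j)\|_{\kappa'|\cdot-y|}$. By \eqref{lip} for the weight $\kappa|\cdot-y|$, a peak exists at every time, and $V(t)\le Ce^\kappa t$. Also $V(0)=0$. From a peak outside $B_n(y)$, the weight falls by $\kappa'n$ in $n$ steps. The Markov property and Proposition \ref{advance} give
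\[
Ce^\kappa t\ge\E V(t)\ge\kappa'\sum_{j<t}(np_j/4-C_1).
\]
Choose $n\ge4(C_1+1)/\eta$, and then choose $\kappa'\ge Ce^\kappa$ large enough for this $n$.
\end{proof}

\section{Entropy production and exponential growth}\label{growth}

We prove growth in three stages: for a random perturbation spread over the whole lattice, for the best perturbation started at a given site, and for an arbitrary perturbation. Since $\theta=0$, the flow on a torus preserves the symplectic form, given on each orbit by $\omega([b,\mu],u)=\langle b,u\rangle$. It therefore preserves $\vol^{\otimes\Lambda}$, which we call equilibrium.

\subsection{The entropy balance}

\begin{proposition}\label{entropy}
There is $c_1>0$ such that, in equilibrium and for all large $T$,
\[
\E\log\Big(1+\sum_z\|K_{0,T}(0,z)\|\Big)\ge c_1T .
\]
\end{proposition}

\begin{proof}
Let the $\tilde v_x(0)$ be independent of each other and of everything else, with a smooth radial density supported in $\{\frac12\le|v|\le1\}$. It suffices to show that $\E\log(1+|v_0(T)|)\ge c_1T$. The vector $v(0)$ is $1$-regular at the origin. Fix $\kappa'$ and $n$ from Corollary \ref{harnack} with $\kappa=1$ and $\eta=\frac12$. Steps 1--3 take place on a large torus, with constants independent of $M$ and $T$.

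\emph{Step 1: Fisher information.} Let $X_0$ be the tangent lift of the drift. Let $X_x^i$ be the tangent lift of the field $[e_i,\mu_x]$, where $(e_i)$ is an orthonormal basis of $\fg$. These fields preserve the natural measure on $(T\cO)^{\Lambda}$. The density $f_t$ of $(\mu(t),v(t))$ is smooth and compactly supported. The quantity
\[
\iota=\frac1T\int_0^T\sum_i\int\frac{|X_x^if_t|^2}{f_t}\,dt
\]
does not depend on $x$, by translation invariance. With $S(t)=-\int f_t\log f_t$, the Fokker--Planck equation gives
\begin{equation}\label{balance}
\tfrac12\sigma^2M^dT\iota\le S(T)-S(0)\le CM^d\big(1+\E\log(1+|v_0(T)|)\big).
\end{equation}
For the first inequality, differentiate $\int[(f_t+\epsilon)\log(f_t+\epsilon)-\epsilon\log\epsilon]$ and let $\epsilon\to0$. For the second, compare $f_T$ with the product of the probability densities proportional to $(1+|v_x|)^{-m-1}$.

Let $\nu$ be the measure with density $T^{-1}\int_0^Tf_t\,dt$. Integration by parts gives $|\nu(X_x^i\chi)|\le\sqrt\iota\,\sup|\chi|$. In the same way,
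\begin{equation}\label{almost}
|\nu(\chi\circ\rho)-\nu(\chi)|\le C\sqrt\iota\,\sup|\chi|
\end{equation}
when $\rho$ is a rotation $(\mu_x,v_x)\mapsto(g\mu_x,gv_x)$, or a fibre rotation $v_x\mapsto\exp(\phi\ad_{\mu_x})v_x$ with $\phi$ bounded. Indeed, both are flows of measure preserving fields $\sum_ic_iX_x^i$ with bounded coefficients.

On $T_\mu\cO$, write $\ad_\mu=\cI\,|\!\ad_\mu\!|$ in polar form. Then $\cI^2=-1$, and $\cI$ preserves both $\omega$ and the invariant inner product
\[
(u,u')_*=\omega(u,\cI u')=\langle|\!\ad_\mu\!|^{-1}u,u'\rangle .
\]
Put
\[
\cN=\sum_ze^{-2(\kappa'+1)(|z|-n-1)_+}|v_z|_*^2,\qquad Q=\cN^{-1}\sum_{|z|\le n}|v_z|_*^2 .
\]
The function $\cN$ is invariant under the rotations above, and $|X_0\cN|\le C\cN$.

Fix an edge $\{x,x'\}$ in $B_{n+1}(0)$. Let $\psi=P/\cN$, where $P$ is a quadratic form in $(v_x,v_{x'})$ depending smoothly on $(\mu_x,\mu_{x'})$. Then $\psi$, $X_0\psi$ and $X_z^i\psi$ are bounded, and $X_z^i\psi=0$ for $z\neq x,x'$. Integrating It\^o's formula for $\psi$ over $[0,T]$ gives $|\nu(X_0\psi)|\le C(\sqrt\iota+T^{-1})$. Let $\rho$ be the product of the fibre rotations at $x$ and $x'$ with bounded angles $\phi$ and $\phi'$. Applying the last bound to $\psi\circ\rho^{-1}$ and using \eqref{almost}, we find
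\begin{equation}\label{conj}
\big|\nu\big((\rho^*X_0)\psi\big)\big|\le C(\sqrt\iota+T^{-1}).
\end{equation}

\emph{Step 2: isolating one edge.} The only part of $\rho^*X_0$ that depends on both angles is the conjugate of the vertical linear field
\[
(Av)_x=-[\J v_{x'},\mu_x],\qquad(Av)_{x'}=-[\J v_x,\mu_{x'}].
\]
The eigenvalues of $\ad_\mu$ on $T_\mu\cO$ are non-zero and do not depend on $\mu$. So there are finitely supported signed measures $\alpha_0,\alpha_1$ on $\mathbb R$, each of total mass zero, with
\[
\int e^{\pm\phi\ad_\mu}\,d\alpha_0(\phi)=1,\qquad\int e^{\pm\phi\ad_\mu}\,d\alpha_1(\phi)=\pm\cI\quad\text{on }T_\mu\cO.
\]
Integrating $\rho^*X_0$ against $\frac12(\alpha_0\otimes\alpha_0-\alpha_1\otimes\alpha_1)$ and against $-\frac12(\alpha_0\otimes\alpha_1+\alpha_1\otimes\alpha_0)$ gives, respectively,
\[
Y=\tfrac12(A+\cI A\cI)\qquad\text{and}\qquad Y'=\cI Y .
\]
Hence \eqref{conj} holds with $Y$ or $Y'$ in place of $\rho^*X_0$.

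The bilinear form $\mathcal B(v,v')=\omega(Av,v')=-\langle\J v_{x'},v'_x\rangle-\langle\J v_x,v'_{x'}\rangle$ is symmetric. We have
\begin{align*}
2(Yv,v')_*&=\mathcal B(v,\cI v')+\mathcal B(\cI v,v'),\\
2(Y'v,v')_*&=\mathcal B(v,v')-\mathcal B(\cI v,\cI v').
\end{align*}
Thus $Y$ and $Y'$ are symmetric operators. The vectors $Yv$ and $Y'v$ are orthogonal and have equal length. The weights in $\cN$ equal one at $x$ and $x'$, so Bessel's inequality gives
\[
(Y^2+Y'^2)\log\cN=\frac{8|Yv|_*^2}{\cN}-\frac{4(v,Yv)_*^2+4(v,Y'v)_*^2}{\cN^2}\ge\frac{4|Yv|_*^2}{\cN}.
\]
On the left, $Y$ and $Y'$ act as vector fields. Both $Y\log\cN$ and $Y'\log\cN$ are test functions of the type allowed in Step 1. Therefore
\begin{equation}\label{squeeze}
\nu\big(|Yv|_*^2/\cN\big)\le C(\sqrt\iota+T^{-1}).
\end{equation}

\emph{Step 3: non-degeneracy.} By \eqref{almost}, we may replace $|Yv|_*^2$ in \eqref{squeeze} by its average over the rotations at $x$ and $x'$. This average is a sum of two non-negative quadratic forms, in $v_x$ and in $v_{x'}$. We claim that they are positive definite.

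Suppose that the second vanishes at $u\ne0$. Fix $g'\in G$, and put $b=\J g'u$ and $b'=\J g'\cI u$. Then $\langle b,u'\rangle=\langle b',\cI u'\rangle$ for every vector $u'$ tangent to $\cO$ at any point. Equivalently,
\[
\ad_\mu b=|\!\ad_\mu\!|\,b'\qquad\text{for all }\mu\in\cO .
\]
Average over $\mu$. The left side gives zero. The right side gives a positive multiple of $b'$, because the adjoint representation is irreducible. Hence $b'=0$, so $b$ is central and $b=0$. Thus $\J$ vanishes on the orbit of $u$, contrary to $\J\neq0$. The first form is treated in the same way.

By compactness, the average is at least $c(|v_x|_*^2+|v_{x'}|_*^2)$. Summing over edges, we obtain $\nu(Q)\le C(\sqrt\iota+T^{-1})$.

\emph{Step 4: conclusion.} Insert \eqref{balance}, and let $M\to\infty$ at fixed $T$, using Lemma \ref{cont} and bounded convergence. On $\Z^d$ this gives
\[
\frac1T\int_0^T\E Q(t)\,dt\le C\Big(\frac{1+\E\log(1+|v_0(T)|)}{T}\Big)^{1/2}+\frac CT .
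\]
Whenever $v(j)$ has a peak in $B_n(0)$ for the weight $\kappa'|\cdot|$, we have $Q(j)\ge c$. Also $|dQ/dt|\le C$. By Corollary \ref{harnack}, the left side is at least a positive constant for large $T$, and the result follows.
\end{proof}

\subsection{Growth from a given site}
We now use reflection symmetry to exclude a systematic drift of the perturbation. For $\kappa\geq1$, introduce the $\kappa$-weight
\begin{equation}\label{weight}
w_T(x)=\kappa\sum_{i=1}^d\big(T^4+x_i^2\big)^{1/2}.
\end{equation}
It is within a bounded distance of $\kappa|x|$, and
\begin{equation}\label{second}
w_T(y+x)+w_T(y-x)-2w_T(y)\le\kappa|x|^2/T^2 .
\end{equation}
For $s<T$, put
\[
F_s(z)=\sup_xe^{-w_T(x)}\|K_{s,T}(x,z)\| .
\]

\begin{proposition}\label{column}
There is $c_2>0$ such that, for each $\kappa\ge1$, all large $T$, all $s\in[\sqrt T,3\sqrt T]$, all sites $y$ and all initial configurations,
\[
\E\log F_s(y)\ge c_2T-w_T(y).
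\]
\end{proposition}

\begin{proof}
Let $M=\lceil T^2\rceil$ and $R=C_2T$. Choose $C_2$ so large that, by \eqref{LR}, the blocks $K_{0,t}(x,0)$ and $K_{0,t}(0,x)$ with $t\le T$ and $|x|>R$ have norms summing to at most $e^{-T}$. On $\Lambda_M$, put $t=T-s$ and $\mathcal K=\max_{|x|\le R}\|K_{0,t}(x,0)\|$. Since $K_{0,t}$ is symplectic,
\[
\mathcal K\ge cT^{-d/2},\qquad\|K_{0,t}^{-1}(0,x)\|\le C\|K_{0,t}(x,0)\| .
\]
The inverse flow has the law of the flow with $(h,\J)$ replaced by $(-h,-\J)$, see \cite{Kun}, and it preserves equilibrium. Apply Proposition \ref{entropy} to that system, and transfer it to $\Lambda_M$ by Lemma \ref{local}. In equilibrium on $\Lambda_M$, we obtain
\begin{equation}\label{colK}
\E\log\mathcal K\ge ct-C\log T .
\end{equation}

Now return to $\Z^d$ and define
\[
\Gamma^\pm=\max_{|x|\le R}\big\{\log\|K_{s,T}(y+x,y)\|-w_T(y\pm x)+w_T(y)\big\}.
\]
Then $\log F_s(y)+w_T(y)\ge\Gamma^+$. Replace the dynamics by that on a torus $\Lambda_M$ centred at $y$, keeping the same deterministic weights. For the torus, $|\Gamma^\pm|\le C\kappa T$. By Lemma \ref{local}, the replacement changes the blocks by at most $e^{-cT^2}$, so it changes $\Gamma^+$ by $o(1)$. By Lemma \ref{mixing}, replacing the state at time $s$ by an equilibrium state changes $\E\Gamma^+$ by $o(1)$ as well.

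In equilibrium, reflection through $y$ shows that $\Gamma^+$ and $\Gamma^-$ have the same law. Evaluate both at the site which maximises $\|K_{s,T}(y+x,y)\|$, and use \eqref{second}. This gives
\[
\E\Gamma^+=\tfrac12\E(\Gamma^++\Gamma^-)\ge\E\log\mathcal K-\tfrac12\kappa C_2^2,
\]
and \eqref{colK} completes the proof.
\end{proof}

\subsection{Growth of a given perturbation}
It remains to show that an arbitrary perturbation picks up the growth just found. For this we use higher derivatives of the kick.

\begin{proposition}\label{grow}
For each $\kappa\geq1$, the following holds for all sufficiently large $T$, with $w=w_T$. If $v$ is an infinitesimal perturbation and $v(0)$ has a peak for $w$, then
\[
\E\log\big(\|v(T)\|_w/\|v(0)\|_w\big)\ge1 .
\]
\end{proposition}

\begin{proof}
Let $y$ be the peak, and normalise $|v_y(0)|=1$. By \eqref{lip}, there is $C_\kappa$ such that, for all $s$ and $z$,
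\begin{equation}\label{crude}
\big|\log\|v(T)\|_w+w(y)\big|\le C_\kappa T,\qquad\big|\log F_s(z)+w(z)\big|\le C_\kappa T .
\end{equation}
Fix $\eta,\epsilon>0$ with $10\eta C_\kappa+2(m+1)\epsilon\le c_2/2$, and put $R=4C_\kappa/\epsilon$. Take $\kappa'$ and $n$ from Corollary \ref{harnack}. For the rest of the proof, constants may depend on these choices, but not on $T$ or on the initial data.

\emph{Step 1: a good starting time.} Put $w'=\kappa'|\cdot-y|$. By Corollary \ref{harnack}, there is a deterministic integer $j\in[\sqrt T,2\sqrt T]$ such that, with probability at least $1-3\eta$, $v(j)$ has a peak in $B_n(y)$ for $w'$. Put $s=j+1$ and $U=\|v(s)\|_{w'}$. By \eqref{lip}, $U\ge e^{-C\sqrt T}$. Let $\pi_i$ be the projection onto the root plane $\fm_i$. By the Markov property and Proposition \ref{nonzero}(2), there is $c_*>0$ such that
\[
\mathcal G=\big\{|\pi_i\tilde v_z(s)|\ge c_*U\text{ for all }i\text{ and all }z\in B_R(y)\big\}
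\]
has probability at least $1-4\eta$.

\emph{Step 2: a good site.} Put $\tau=e^{-2\epsilon T}$ and $F=F_{s+\tau}$. Let $y^*$ maximise $F(z)e^{-\epsilon T|z-y|}$, with a fixed rule for ties. For large $T$, \eqref{crude} shows that $y^*$ exists and lies in $B_R(y)$. By construction,
\begin{equation}\label{Freg}
F(y^*)\ge F(y),\qquad F(z')\le e^{\epsilon T|z'-y^*|}F(y^*)\quad\text{for all }z'.
\end{equation}
The function $F$ is determined by $\mu(s+\tau)$ and the later increments of the noise. It is therefore unaffected by a kick during $[s,s+\tau]$.

\emph{Step 3: the kick.} Fix $z\in B_R(y)$, and kick at $z$ during $[s,s+\tau]$. Write $\phi=u\tau$ and $\Phi(\phi)=\tilde v^u(T)$. Let $\Psi$ be the kicked propagator, and let $D_z$ act as $D$ at the site $z$ and as zero elsewhere. For $1\le k\le m$, the derivative $\partial_\phi^k\Phi$ is the average, over $s<s_1<\dots<s_k<s+\tau$, of
\[
K_{s+\tau,T}\,\Psi_{s_k,s+\tau}D_z\Psi_{s_{k-1},s_k}D_z\cdots D_z\Psi_{s,s_1}\tilde v(s).
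\]
Each factor $\Psi$ differs from the identity by $O(\tau e^{\epsilon T})=O(e^{-\epsilon T})$ in the $\ell^\infty$ and $\ell^1$ norms of any $\epsilon T$-weight. Also $\|v(s)\|_{\epsilon T|\cdot-z|}\le CU$. On the event $\{y^*=z\}$, we control the last propagator by \eqref{Freg} and the $\ell^1$ bound. This gives, for $0\le\phi\le\tau$,
\begin{equation}\label{deriv}
\big\|\partial_\phi^k\Phi-K_{s+\tau,T}(\cdot,z)D^k\tilde v_z(s)\big\|_w\le Ce^{-\epsilon T}UF(z).
\end{equation}

The eigenvalues of $D$ on $\fm$ are distinct and non-zero. On $\mathcal G$, Vandermonde's formula therefore expresses each unit vector of $\fm$ as a combination of $D\tilde v_z(s),\dots,D^m\tilde v_z(s)$, with coefficients of size at most $C/U$. Hence, for some $k\leq m$,
\[
\|K_{s+\tau,T}(\cdot,z)D^k\tilde v_z(s)\|_w\ge cUF(z).
\]
Choose a linear functional $\ell$ of norm one which attains this norm. By \eqref{deriv}, $|\partial_\phi^k\ell(\Phi)|\ge\frac c2UF(z)$ on $[0,\tau]$ for large $T$.

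Recall the sublevel estimate: if $|f^{(k)}|\ge1$ on an interval, then $\mathrm{Leb}\{|f|\le\lambda\}\le C_k\lambda^{1/k}$, see \cite{CCW}. On $\mathcal G\cap\{y^*=z\}$, it gives
\[
\mathrm{Leb}\big\{u\in[0,1]:\|v^u(T)\|_w\le\tau^{m+1}UF(z)\big\}\le C\tau^{(m+1)/k-1}\le C\tau^{1/m}.
\]
By Lemma \ref{kick}, the probability that $\mathcal G$ holds, $y^*=z$ and $\|v(T)\|_w\le\tau^{m+1}UF(z)$ tends to zero as $T\to\infty$.

\emph{Step 4: conclusion.} Sum over the finitely many $z\in B_R(y)$. With probability at least $1-5\eta$,
\[
\log\|v(T)\|_w\ge\log F(y)-2(m+1)\epsilon T-C\sqrt T .
\]
On the complement, \eqref{crude} gives $\log\|v(T)\|_w\ge\log F(y)-2C_\kappa T$. By Proposition \ref{column},
\[
\E\log\|v(T)\|_w+w(y)\ge\tfrac12c_2T-C\sqrt T .
\]
Since $\log\|v(0)\|_w=-w(y)$, this proves the result.
\end{proof}

\paragraph{\bf Summary.} Without dissipation, a perturbation gains in the weighted norm in two situations. It gains in unit time if its peak lies on a steep slope of the weight. It gains in time $T$ if it is infinitesimal.

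\section{The butterfly effect and random attractors}\label{RA}

\subsection{Instability of the synchronised state}
We now restore the dissipation. Write $N_x(\delta)=\sup_ze^{-\kappa|z-x|}|\delta_z|$.

\begin{theorem}\label{main}
Let $\J\neq0$ and $\sigma>0$. There are positive constants $\theta_0,M_0,\kappa,p,\gamma,C$ with the following property. Let $0\le\theta\le\theta_0$, and let $\Lambda=\Z^d$ or $\Lambda=\Lambda_M$ with $M\ge M_0$. For any two distinct solutions of \eqref{SDE} with the same noise, their difference satisfies
\begin{equation}\label{drift}
\E\,N_x(\delta(t))^{-p}\le Ce^{-\gamma t}N_x(\delta(0))^{-p}+C
\end{equation}
for all $x\in\Lambda$ and $t\ge0$. Every bounded infinitesimal perturbation satisfies the same inequality without the last term, and
\begin{equation}\label{lyap}
\liminf_{t\to\infty}\frac1t\log N_x(v(t))\ge\frac\gamma p\qquad\text{almost surely.}
\end{equation}
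\end{theorem}

\begin{proof}
Fix $n\ge4(C_1+1)$, and take $\kappa\geq1$ large enough for Proposition \ref{advance}. Then take an integer $T$ large enough for Proposition \ref{grow}, and put $w=w_T$. This is a $\kappa$-weight on every torus too. Write $\Delta_t=\log(\|\delta(t)\|_w/\|\delta(0)\|_w)$.

We claim that there are $\theta_0,M_0,r_0>0$ such that, for the systems in the statement, every finite perturbation with $\|\delta(0)\|_w\le r_0$ satisfies
\begin{equation}\label{alt}
\E\Delta_1\ge\tfrac12\qquad\text{or}\qquad\E\Delta_T\ge\tfrac12 .
\end{equation}
Otherwise there are counterexamples $\delta^k$, with $\theta_k\to0$ and $\|\delta^k(0)\|_w\to0$, on $\Z^d$ or on tori with $M\to\infty$. Let $y_k$ be a peak of $\delta^k(0)$, and put $\epsilon_k=|\delta^k_{y_k}(0)|$. Translate $y_k$ to the origin. Pass to a subsequence along which $\epsilon_k$, the initial frames, the vectors $\delta^k(0)/\epsilon_k$ and the weights $w(y_k+\cdot)-w(y_k)$ all converge pointwise.

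Lemma \ref{cont} gives a limiting perturbation of the system on $\Z^d$ with $\theta=0$. It has a peak at the origin for the limiting $\kappa$-weight $w_\infty$. A supremum is lower semicontinuous, and the increments $\Delta_t$ are bounded by \eqref{lip}. By Fatou's lemma, the limit has $\E\Delta_1\le\frac12$ and $\E\Delta_T\le\frac12$ for the weight $w_\infty$.

If $y_k$ has a bounded subsequence, then $\epsilon_k\to0$. The limit is infinitesimal, and $w_\infty$ is a translate of $w$ up to a constant. This contradicts Proposition \ref{grow}. If $|y_k|\to\infty$, then $n$ steps towards the origin along the largest coordinate of $y_k$ lower $w$ by $\kappa n-o(1)$. So $w_\infty(z)\le-\kappa n/2$ for some $z\in B_n(0)$, and this contradicts Proposition \ref{advance}. The claim follows.

Put $V=\|\delta\|_w^{-p}$, and let $P_t$ be the semigroup of the pair of solutions. Since the increments are bounded, \eqref{alt} implies that $\E e^{-p\Delta_t}\le1-p/4$ for $t=1$ or $t=T$, if $p$ is small. When $\|\delta(0)\|_w>r_0$, we have $P_1V\le C$. Thus each initial state has a time $t\in\{1,T\}$ with
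\[
P_tV\le(1-p/4)V+C .
\]
Choose $\gamma>0$ with $(1-p/4)e^{\gamma T}\le1$. We show by induction on the integer $k$ that
\[
P_kV\le Ae^{-\gamma k}V+AC\sum_{j\le k}e^{-\gamma(j-T)},
\]
where the sum is over $j\geq0$. For $k\le T$, this holds for large $A$ by \eqref{lip}. For $k>T$, write $P_kV=P_t(P_{k-t}V)$, with $t$ chosen according to the initial state, and apply the induction hypothesis.

The sum is bounded, and $\|\cdot\|_w$ is equivalent to $N_0$. This proves \eqref{drift} for $x=0$ and integer times. The general case follows from translation invariance and \eqref{lip}.

Given a bounded tangent vector $v$, take finite perturbations with $\delta^\epsilon(0)/\epsilon\to v$ in $\ell^\infty$. Multiply \eqref{drift} by $\epsilon^p$, and let $\epsilon\to0$, using Lemma \ref{cont} and Fatou's lemma. This removes the last term. Markov's inequality, the Borel--Cantelli lemma and \eqref{lip} then give \eqref{lyap}.
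\end{proof}

\begin{remark}[On the hypotheses]
The condition $\J\ne0$ is necessary, since uncoupled sites do not influence each other. No other condition is placed on $\J$, and $h$ may vanish. Some bound on $\theta$ is also necessary, by Proposition \ref{sync} below.
\end{remark}

\subsection{The light cone}

\begin{theorem}\label{butterfly}
Let $\Lambda=\Z^d$ and $0\le\theta\le\theta_0$. There are constants $b,C>0$ such that the difference of any two distinct solutions with the same noise has the following properties.
\begin{enumerate}
\item For each $\eta>0$ there is $\epsilon>0$, independent of the solutions, such that $\Prob(|\delta_x(t)|\le\epsilon)\le\eta$ whenever, for some site $y$,
\[
t\ge C\Big(1+|x-y|+\log^+\frac1{|\delta_y(0)|}\Big).
\]
\item Almost surely,
\[
\lim_{\epsilon\to0}\ \limsup_{t\to\infty}\ \frac{\#\{x\in B_{bt}(0):|\delta_x(t)|\le\epsilon\}}{\#B_{bt}(0)}=0 .
\]
\item If the initial conditions differ only at $y$, then $|\delta_x(t)|\le e^{Ct-|x-y|}|\delta_y(0)|$.
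\end{enumerate}
\end{theorem}

\begin{proof}
Part (3) is \eqref{lip} for the weight $-|\cdot-y|$.

For part (1), note that $N_x(\delta(0))\ge e^{-\kappa|x-y|}|\delta_y(0)|$. For the stated times, \eqref{drift} gives $\E N_x(\delta(t-1))^{-p}\le C$. So $N_x(\delta(t-1))\ge c(\eta)$ with probability at least $1-\eta/2$. Apply Proposition \ref{nonzero}(1) to the last unit of time.

For part (2), put $b=\gamma/(2p\kappa)$. Fix $\eta>0$, and choose $\epsilon$ so that part (1) holds with $4\epsilon$. Put $s=t-\log^2t$. For large $t$, \eqref{drift} gives $\E N_x(\delta(s))^{-p}\le C$ on $B_{bt}(0)$. Outside an event of probability $O(t^{-2})$, we therefore have
\[
N_x(\delta(s))\ge t^{-(d+2)/p}\qquad\text{for all }x\in B_{bt}(0).
\]
Condition on such a state at time $s$. By part (1), each of these sites has $|\delta_x(t)|\le4\epsilon$ with conditional probability at most $\eta$.

Let $r=\lceil\log^3t\rceil$. Define $\delta_x^*$ as $\delta_x(t)$, but with the noise outside $B_r(x)$ switched off during $[s,t]$. By Lemma \ref{local}, $|\delta_x^*-\delta_x(t)|\le\epsilon$ for large $t$. The events $\{|\delta_x^*|\le3\epsilon\}$ have conditional probability at most $\eta$. They are conditionally independent within each residue class modulo $2r+1$.

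Apply Hoeffding's inequality in each class. Outside an event of probability $Cr^d\exp(-c\eta^2(t/r)^d)$, the fraction of sites of $B_{bt}(0)$ with $|\delta_x(t)|\le2\epsilon$ is at most $2\eta$. These probabilities are summable along any arithmetic progression of times. Each $|\delta_x(t)|$ is uniformly Lipschitz in $t$. Taking a sufficiently fine progression, we conclude that the upper limit in (2) is at most $2\eta$ almost surely. Now let $\eta\to0$.
\end{proof}

Parts (1) and (3) together show that a change of size $\epsilon$ at one site needs a time of order $r+\log(1/\epsilon)$ to produce a change of order one at distance $r$. Part (2) gives the lower bound $b$ for the butterfly velocity.

\subsection{Random attractors}
Let $\Prob_\infty$ be a stationary law of \eqref{SDE}. One exists because $\cO^\Lambda$ is compact and the flow is continuous. Extend the noise to negative times, and transport $\Prob_\infty$ by the flow from time $-t$ to time $0$. As $t\to\infty$, the image converges almost surely to the \emph{sample measure} $\Prob_\omega$, by martingale convergence \cite{Cra}. Synchronisation by noise would make $\Prob_\omega$ a point mass.

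\begin{corollary}\label{attractor}
Let $0\le\theta\le\theta_0$.
\begin{enumerate}
\item On $\Z^d$, for every stationary law, almost surely no one-site marginal of $\Prob_\omega$ has an atom.
\item On every torus with $M\ge M_0$, the top Lyapunov exponent is at least $\gamma/p$, and the sample measures of the Gibbs measure are SRB measures.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By Girsanov's theorem, the one-site marginals of $\Prob_\infty$ are absolutely continuous. Two independent samples of $\Prob_\infty$ are therefore almost surely distinct. Under a common noise, their joint law converges weakly to $\E[\Prob_\omega\otimes\Prob_\omega]$. By Theorem \ref{butterfly}(1), this limit gives mass at most $\eta$ to the open set $\{|\mu_x-\mu_x'|<\epsilon\}$. Hence it gives no mass to $\{\mu_x=\mu_x'\}$.

(2) The bound is \eqref{lyap}. For an elliptic stochastic differential equation on a compact manifold with a positive top exponent, Ledrappier and Young \cite{LY} proved that the sample measures have absolutely continuous conditional measures on unstable manifolds. This is the SRB property.
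\end{proof}

\section{Lie--Poisson example: the rigid body lattice}\label{example}

\subsection{The stochastic lattice}
Take $\fg=\mathfrak{so}(3)\cong\mathbb R^3$, and let $\cO$ be the unit sphere. Equation \eqref{SDE} becomes
\begin{gather*}
d\boldsymbol\Pi_x=\boldsymbol\Omega_x\times\boldsymbol\Pi_x\,dt+\theta\,\boldsymbol\Pi_x\times(\boldsymbol\Pi_x\times\boldsymbol\Omega_x)\,dt+\sigma\circ d\boldsymbol W_x\times\boldsymbol\Pi_x,\\
\boldsymbol\Omega_x=\mathbb I^{-1}\boldsymbol\Pi_x-\boldsymbol B-\sum_{y\sim x}\J\boldsymbol\Pi_y ,
\end{gather*}
where $\mathbb I$ is a moment of inertia and $\boldsymbol B$ is an external field. For $\boldsymbol B=0$, this is a lattice of the rigid bodies of \cite{ADH}, coupled as in \cite{AT}. Without the inertia term, it is the LLG equation with thermal noise. The results of Section \ref{RA} apply to the Heisenberg, XY and Ising couplings alike, of either sign and of any strength.

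\subsection{A transition to synchronisation}
The conclusions can fail when the dissipation is not small.

\begin{proposition}\label{sync}
Omit the inertia term, and fix $\boldsymbol B\ne0$, $\sigma>0$ and $\theta=1$. If $\|\J\|$ is small enough, there are $q,c,C>0$ such that any two solutions on $\Z^d$ with the same noise satisfy
\[
\sup_x\E|\delta_x(t)|^q\le Ce^{-ct}.
\]
\end{proposition}

\begin{proof}
For unit vectors, $\delta_x\cdot\boldsymbol\Pi_x'=-\delta_x\cdot\boldsymbol\Pi_x=\frac12|\delta_x|^2$. Hence
\[
\frac d{dt}|\delta_x|\le-\tfrac12\boldsymbol B\cdot(\boldsymbol\Pi_x+\boldsymbol\Pi_x')|\delta_x|+C\|\J\|\sum_{|z-x|\le1}|\delta_z| .
\]
For $\J=0$, each spin is an elliptic diffusion with stationary density proportional to $\exp(2\boldsymbol B\cdot\boldsymbol\Pi/\sigma^2)$. Under this density, $\boldsymbol B\cdot\boldsymbol\Pi$ has positive mean. So there is $T$ such that, for the uncoupled motion,
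\[
Z=\tfrac12\int_0^T\boldsymbol B\cdot(\boldsymbol\Pi_x+\boldsymbol\Pi_x')\,dt
\]
has mean at least one for all initial points. As $Z$ is bounded, $\E e^{-qZ}\le1-q/2$ for some $q\in(0,1)$.

The coupled and uncoupled spins differ by at most $C_T\|\J\|$ on $[0,T]$. Using \eqref{lip} and $(r+r')^q\le r^q+r'^q$, we get
\[
\E|\delta_x(T)|^q\le(1-q/2)e^{C_T\|\J\|}|\delta_x(0)|^q+C_T\|\J\|^q\sum_ze^{-q|z-x|}|\delta_z(0)|^q .
\]
For small $\|\J\|$, the coefficients on the right sum to less than one. Iterate using the Markov property.
\end{proof}

Fix such a $\J\neq0$. The same infinite lattice then synchronises exponentially fast at $\theta=1$, and shows the butterfly effect for all small $\theta$.

\section{Conclusion and open problems}

Weakly damped lattices of compact coadjoint orbits are chaotic for every non-zero coupling and every noise amplitude. The proof rests on the inequality \eqref{drift}, whose constants do not depend on the volume. This one inequality controls both the growth of a small perturbation and the advance of a saturated one.

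Several questions remain open.
\begin{itemize}
\item The threshold $\theta_0$ and the velocity $b$ come from compactness arguments. We have no explicit values for them, and we do not know whether the transition of Section \ref{example} occurs at a single value of $\theta$.
\item We have bounded the damaged region between two cones. It should have a deterministic limiting shape.
\item At $\theta=0$, we expect the two solutions to become independent inside the cone. We have proved only that they stay apart.
\item The argument uses isotropic noise at every site. It does not cover the deterministic Heisenberg chain of \cite{Das}, non-compact orbits, or the continuum LLG equation.
\end{itemize}

\appendix

\section{Standard estimates}

The first lemma uses the one-step Gaussian approximation of \cite{FP}. Combining the other two, as we did in Proposition \ref{column}, is a device of \cite{SZ}.

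\begin{lemma}\label{ito}
Let $dX=b\,dt+\varsigma\cdot dW$, where $W$ is a finite dimensional Wiener process, $b$ and $\varsigma$ are bounded and adapted, and $\varsigma$ is continuous. Let $Z_t=Z_0+\int_0^tX_s\,ds$. For each fixed $t>0$, almost surely $\varsigma_t=0$ on the event $\{X_t=0\}\cup\{Z_t=0\}$.
\end{lemma}

\begin{proof}
As $\tau\to0$, with errors understood in probability,
\begin{align*}
X_t&=X_{t-\tau}+\varsigma_{t-\tau}\cdot(W_t-W_{t-\tau})+o(\tau^{1/2}),\\
Z_t&=Z_{t-\tau}+\tau X_{t-\tau}+\varsigma_{t-\tau}\cdot\int_{t-\tau}^t(W_s-W_{t-\tau})\,ds+o(\tau^{3/2}).
\end{align*}
Given the past at time $t-\tau$, the main terms are Gaussian, with variances $|\varsigma_{t-\tau}|^2\tau$ and $|\varsigma_{t-\tau}|^2\tau^3/3$. Hence $\Prob(X_t=0,\,|\varsigma_t|>\epsilon)\le C\eta/\epsilon$ for all $\eta,\epsilon>0$. The same bound holds for $Z_t$. Let $\eta\to0$, and then $\epsilon\to0$.
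\end{proof}

\begin{lemma}\label{local}
Consider two systems with the same parameters, each on $\Z^d$ or on a torus of side greater than $2r+2$. Suppose that their initial frames and noise paths agree on $B_r(y)$. Then, for $x,z\in B_{r/2}(y)$ and $0\le s\le t$,
\[
|\mu_x(t)-\mu_x^*(t)|+\|K_{s,t}(x,z)-K^*_{s,t}(x,z)\|\le Ce^{Ct-r/2}.
\]
\end{lemma}

\begin{proof}
Realise $G$ as a group of matrices. Apply Gronwall's inequality to
\[
\max_{x\in B_r(y)}e^{-|x-y|}\big|g_x^{-1}(a_x-a_x^*)\big| .
\]
The neighbours outside the ball contribute a source of size $Ce^{-r}$. Hence the frames at $x$, and the coefficients of \eqref{inf} at $x$, differ by at most $Ce^{Ct-r+|x-y|}$. By \eqref{LR}, the difference of the two columns started at $z$ solves a linear equation on $B_r(y)$ whose source is at most $Ce^{Ct-r+|z-y|}$. Apply Gronwall's inequality again, in the supremum norm.
\end{proof}

\begin{lemma}\label{mixing}
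Let $\theta=0$ and $\Lambda=\Lambda_M$. For every initial configuration and $t\ge1$, the law of $\mu(t)$ is within $CM^{d/2}e^{-ct}$ of $\vol^{\otimes\Lambda}$ in total variation.
\end{lemma}

\begin{proof}
By Girsanov's theorem, the law of $\mu(1)$ has entropy at most $CM^d$ relative to the law of the driftless process. The latter has density at most $C^{M^d}$ with respect to $\vol^{\otimes\Lambda}$. So the entropy of $\mu(1)$ relative to $\vol^{\otimes\Lambda}$ is at most $CM^d$.

The drift preserves $\vol^{\otimes\Lambda}$. This entropy therefore decreases at a rate equal to $\sigma^2/2$ times the Fisher information. The compact connected manifold $\cO$ satisfies a logarithmic Sobolev inequality, and its products satisfy it with the same constant \cite{BGL}. Thus the entropy decays exponentially, at a rate independent of $M$. Pinsker's inequality completes the proof.
\end{proof}

\end{document}
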